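\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,parskip}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}{\mathcal}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\GP}{\ensuremath{\mathsf{GP}}}
\newcommand{\NLS}{\ensuremath{\mathsf{NLS}}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Sharp Global Well-posedness of the NLS Hierarchy\\ with Nonzero Boundary Condition}
\author{Claude}
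\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every equation of the defocusing \NLS{} hierarchy with the boundary condition $|q|\to1$ is globally well-posed in the generalized energy space $X^s$ for all $s>-\frac12$. We also show that, from the second flow on, this range is optimal. The data need not be small, lie in a weighted space, or have limits at infinity. The range $s<0$ appears to be new even for the Gross--Pitaevskii equation.

The proof uses no dispersive estimates. We bound the time transfer matrix of the Lax pair, as an entire function of the spectral parameter, by a rough norm of the solution. Liouville's theorem then identifies weak limits of solutions, and a conservation law with nonnegative density turns weak convergence into strong convergence.
\end{abstract}

\noindent{\sl Keywords:} NLS hierarchy, Gross--Pitaevskii equation, global well-posedness, Weyl functions\\
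{\sl AMS Subject Classification (2020):} 35Q55, 37K10, 34B20

\tableofcontents

\section{Introduction}

The Gross--Pitaevskii equation
\begin{equation}\tag{\GP}
iq_t+q_{xx}=2q(|q|^2-1),\qquad |q(t,x)|\to1\ \text{ as }|x|\to\infty,
\end{equation}
for $q:\R\times\R\to\C$ belongs to an infinite sequence of commuting flows. We determine the regularity at which these flows are well-posed. The answer does not depend on their order.

\textbf{The \NLS{} and \GP{} hierarchies.}
We use the normalization of X.~Liao and R.~Wegner \cite{LW}. Let $F_j=\delta\mc H_j^{\NLS}/\delta\bar q$ be the gradients of the Hamiltonians of the defocusing \NLS{} hierarchy, so that $F_0=q$, $F_1=iq_x$ and $F_2=-q_{xx}+2|q|^2q$. The combinations
\[
G_{2l}=\sum_{j=0}^l\binom{l-\frac12}{l-j}(-4)^{l-j}F_{2j},\qquad
G_{2l+1}=\sum_{j=0}^l\binom{l}{l-j}(-4)^{l-j}F_{2j+1}
\]
are adapted to a background of modulus one. The \GP{} hierarchy consists of the equations
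\begin{equation}\tag{$\GP_n$}\label{GPn}
iq_t=G_n(q).
\end{equation}
The cases $n=0,1$ are rotation and translation, and $n=2$ is \GP.

\textbf{Well-posedness with nonzero boundary condition.}
For \GP, the theory in the energy space goes back to P.~E.~Zhidkov and P.~G\'erard, see \cite{Gerard}. H.~Koch and X.~Liao \cite{KL1,KL2} proved global well-posedness in the spaces $X^s$ for $s\ge0$. For general $n$, Liao and Wegner \cite[Theorem 1.2]{LW} proved global well-posedness for $q=q_*+p$. There $q_*$ is a sufficiently smooth front with limits at $\pm\infty$, and $p\in H^s$, $xp\in H^{s'}$ with integers
\[
s\ge\tfrac{5n-1}2,\qquad \tfrac s2+\tfrac{n-1}4\le s'\le s-n.
\]
More recently, S.~Kotani, Y.~Wang, J.~Xu and S.~Zhang \cite{KWXZ} constructed the flows of order at most $n$ on a class containing $W^{2n+1,\infty}$, with no decay assumption. F.~Klaus \cite{Klaus} treated the cubic equation in $M^{\infty,1}$. All of these results on the higher flows require regularity that grows with $n$.

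\textbf{Integrable equations at low regularity.}
R.~Killip and M.~Vi\c san \cite{KV} introduced the method of commuting flows to solve KdV in $H^{-1}$. With B.~Harrop-Griffiths they showed that cubic \NLS{} and mKdV with decaying data are well-posed in $H^s$ exactly for $s>-\frac12$ \cite{HKV}. Klaus, Koch and B.~Liu \cite{KKL} treated the whole KdV hierarchy in $H^{-1}$. The last two works rely on local smoothing. For the \NLS{} hierarchy with decaying data, J.~Adams \cite{Adams} obtained results whose threshold grows with the order.

\subsection{Main result}

Since $|q|^2$ is not defined at negative regularity, we impose the boundary condition on the smoothed function
\[
r=Jq,\qquad J=(1-\tfrac14\del_x^2)^{-1}.
\]
For $s>-1$ we set
\[
X^s=\{q\in\mc S'(\R):E^s(q)<\infty\},\qquad E^s(q)=\|q_x\|_{H^{s-1}}+\||r|^2-1\|_{L^2}.
\]
We give $X^s$ the metric
\[
d^s(q_1,q_2)=\|\del_x(q_1-q_2)\|_{H^{s-1}}+\||r_1|^2-|r_2|^2\|_{L^2}+|r_1(0)-r_2(0)|.
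\]
For $s\ge0$, membership in $X^s$ amounts to $q_x,\,|q|^2-1\in H^{s-1}$. Thus $X^1$ is the energy space, and $X^s$ is the space of \cite{KL1,KL2} before constant phases are factored out. The map $p\mapsto q_*+p$ is continuous from $H^s$ to $X^s$ for each $q_*\in X^s$, and $1+C_c^\infty$ is dense in $X^s$.

\begin{theorem}[Global well-posedness of the \GP{} hierarchy]\label{main}
Let $n\ge2$ and $s>-\frac12$. The solution map of \eqref{GPn} on $1+C_c^\infty$ has a unique continuous extension
\[
\R\times X^s\to X^s,\qquad(t,q)\mapsto\Phi_n(t)q.
\]
It has the following properties.
\begin{enumerate}[(i)]
\item The maps $\Phi_n(t)$ form a group, and the groups for different $n$ commute. If $E^s(q)\le M$, then $E^s(\Phi_n(t)q)\le C(s,M)$ for all $t\in\R$.
\item If $s\ge\lfloor n/2\rfloor$, then $\Phi_n(t)q$ solves \eqref{GPn} in the sense of distributions. Moreover, for every $q_*\in X^s$ the map $(t,p)\mapsto\Phi_n(t)(q_*+p)-q_*$ is continuous from $\R\times H^s$ to $H^s$.
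\item If $I\ni0$ is an interval and $q\in C(I;X^n)$ solves \eqref{GPn} in the sense of distributions, then $q(t)=\Phi_n(t)q(0)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Optimality of the range]\label{ill}
Let $n\ge2$ and $s\le-\frac12$. There are $q_j\in1+C_c^\infty$ and $t_j\to0$ such that $\|q_j-1\|_{H^s}\to0$, while $\Phi_n(t_j)q_j$ does not converge to the stationary solution $1$ in $H^s_{\mathrm{loc}}$.
\end{theorem}

\begin{remark}[On the notion of solution]
Well-posedness is meant as in \cite{KV,HKV}: rough solutions are the limits of smooth ones. Joint continuity is equivalent to continuity of the solution map from $X^s$ to $C([-T,T];X^s)$ for every $T$. At every regularity, $\Phi_n(t)q$ is also characterized without approximation, by Definition \ref{def} and Lemma \ref{rigid}.
\end{remark}

\begin{remark}[On the comparison with \cite{LW}]
Parts (ii) and (iii) apply in particular to the data of \cite{LW}, and they remove the weights and the assumption of limits at infinity. On our larger spaces we prove continuous dependence, whereas \cite{LW} gives Lipschitz dependence in its weighted spaces. We do not claim that the auxiliary thresholds in (ii) and (iii) are optimal. We use the theorem of \cite{LW} only for data in $1+C_c^\infty$.
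\end{remark}

\subsection{Organization of the paper}

Section \ref{sec2} estimates the Weyl functions of a rough potential in the whole upper half-plane, with polynomial losses near the real axis.

Section \ref{sec3} contains the main idea. Weyl functions evolve by an entire matrix function $T(\lambda)$; this is well known, see \cite{Sakhnovich,LY}. Zhang \cite{Zhang} compares such matrices to prove uniqueness of classical solutions of the hierarchy. The differential equation for $T$ involves $n-1$ derivatives of $q$. We show that $T$ is nevertheless bounded in terms of $E^s(q)$ at the initial and final times alone. It therefore survives weak limits, and it determines them.

Section \ref{sec4} constructs conserved energies with a nonnegative density that control $X^s$ down to $s>-\frac12$. They are relatives of the energies in \cite{KT,KVZ,KL2}. A positive density is also central in \cite{Klaus}. We follow \cite{KV,HKV} in using conservation laws to obtain equicontinuity.

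Section \ref{sec5} proves both theorems. Theorem \ref{ill} adapts a mechanism from \cite{HKV}, namely that the mean of a solution is not conserved. The appendix contains a determinant estimate for $s\ge1$.

\subsection{Notations and definitions}

A prime denotes $\del_x$, $\|\cdot\|_p$ is the $L^p$ norm, and $\sigma_1,\sigma_3$ are the Pauli matrices. A \emph{ray} is a half-line from $0$ into the open upper half-plane $\C_+$. To a potential $q$ we associate
\[
r=Jq,\qquad p=q-r=-\tfrac14r'',\qquad m=|r|^2-1.
\]

\textbf{Function spaces.}
We fix $s_0\in(-\frac12,0)$ and $\tau\in(\frac12,1+s_0)$, with $s_0<s$ whenever $s>-\frac12$ is given. A bound on $E^{s_0}(q)$ bounds $\|r\|_\infty$, $\|r'\|_{H^{1+s_0}}$ and $\|p\|_{H^{s_0}}$. We write $q_j\rightharpoonup q$ if $E^{s_0}(q_j)$ is bounded and $r_j\to r$ locally uniformly. Every sequence with bounded $E^s$ has such a subsequence, and $E^s$ is lower semicontinuous along it.

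To see that $1+C_c^\infty$ is dense in $X^s$, first mollify. Then $q=\varrho e^{i\theta}$ outside a compact interval, with $\varrho-1,\theta'\in H^\infty$. Cut off these two functions, and turn the remaining constant phases to zero over long intervals.

We use the following standard product estimates.
\begin{itemize}
\item $\mc M=\{a\in L^\infty:a'\in H^{s_0}\}$ is a Banach algebra in which the chain rule holds. It acts on $H^\rho$ by multiplication for $|\rho|\le1+s_0$.
\item Multiplication by $q=r+p\in X^{s_0}$ maps $H^\tau$ to $H^{s_0}$, and $\|y^2\|_{H^\tau}\lesssim\|y\|_\infty\|y\|_{H^\tau}$.
\item Indicator functions of intervals are uniformly bounded multipliers on $H^{-s_0}$.
\end{itemize}
A bounded subset of $H^\rho$ is \emph{equicontinuous} if the $H^\rho$ norms of the parts with frequency $|\xi|>K$ tend to zero uniformly as $K\to\infty$.

\textbf{Known facts on the hierarchy.} Let $n\ge2$.
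\begin{enumerate}[(K1)]
\item (\cite[Theorem 1.6]{LW}.) $F_j$ is a polynomial in $q,\bar q$ and their derivatives, with $F_j(e^{i\theta}q)=e^{i\theta}F_j(q)$. In each monomial, the degree and the number of derivatives add up to $j+1$. The part of highest degree is a nonzero multiple of $|q|^jq$ for even $j$, and of $|q|^{j-1}q'$ for odd $j$. Constants of modulus one are stationary for \eqref{GPn}.
\item (\cite[Part I, Chapter III]{FT}.) Equation \eqref{GPn} is equivalent to
\begin{equation}\label{zc}
A_t-B_x+[A,B]=0,\qquad A=\begin{pmatrix}-i\lambda&q\\ \bar q&i\lambda\end{pmatrix}.
\end{equation}
The matrix $B$ is traceless. It is a polynomial in $\lambda$ and in the derivatives of $q,\bar q$ of order at most $n-1$. It satisfies $B(\bar\lambda)=\sigma_1\overline{B(\lambda)}\sigma_1$, and it is conjugated by $e^{i\theta\sigma_3}$ when $q$ is multiplied by $e^{2i\theta}$.
\item (\cite[Theorem 1.2]{LW} with $q_*=1$.) For data in $1+C_c^\infty$, \eqref{GPn} has a global solution with $\langle x\rangle(q-1)\in C(\R;H^l)$ for all $l$. We call such solutions \emph{regular}.
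\end{enumerate}
For a constant $q$ of modulus one, (K1) and \eqref{zc} give $[A,B]=0$. Hence there is a real polynomial $P_n$ such that
\begin{equation}\label{Pn}
B=P_n(\lambda)A\qquad\text{for all constants }q\text{ with }|q|=1.
\end{equation}

\section{Weyl functions of rough potentials}\label{sec2}

For $\lambda\in\C_+$ we set
\[
\eta=\Imag\lambda,\qquad\Lambda=\frac{1+|\lambda|^2}{\eta},\qquad z=\sqrt{\lambda^2-1}\in\C_+,\qquad\beta=i(z-\lambda).
\]
Then $|\beta|<1$, $\Real\beta<0$ and $|z|\ge\eta$. Moreover $\beta\to0$ as $\lambda\to\infty$, and
\begin{equation}\label{beta}
1-2i\lambda\beta=\beta^2,\qquad 2iz\beta=1+\beta^2.
\end{equation}

Let $q\in X^1$, so that $q$ is bounded and continuous. By Weyl theory, $\psi'=A\psi$ has a nonzero solution in $L^2(\R_+)$, unique up to a factor. It satisfies
\[
|\psi_2(x)|^2-|\psi_1(x)|^2=2\eta\int_x^\infty|\psi|^2\gtrsim_{\lambda,q}|\psi(x)|^2.
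\]
The Weyl function $u=\psi_1/\psi_2$ is holomorphic in $\lambda$, has $\sup_x|u|<1$, and solves
\begin{equation}\label{ric}
u'=q-2i\lambda u-\bar qu^2.
\end{equation}
Likewise, the solution in $L^2(\R_-)$ is parallel to $(1,v)^T$, where
\begin{equation}\label{refl}
v(x,\lambda;q)=u(-x,\lambda;\check q),\qquad\check q(x)=-\bar q(-x).
\end{equation}
For a constant $q$ of modulus one, $u=\beta q$ and $v=-\beta\bar q$.

\begin{lemma}\label{weyl}
Let $E^{s_0}(q)\le M$ and $\lambda\in\C_+$. Then \eqref{ric} has exactly one solution $u\in\mc M$ with $\sup_x|u|<1$. With $y=u-\beta r$ and $C=C(M)$ we have
\begin{equation}\label{poly}
(1-|u|^2)^{-1}\le C\Lambda,\qquad\|y\|_{H^{1+s_0}}\le C\Lambda^5.
\end{equation}
Along each ray $\|y\|_{H^\tau}\to0$, uniformly in $q$. If $q_j\rightharpoonup q$, then $u_j\to u$ locally uniformly in $x$.
\end{lemma}

\begin{proof}
\emph{Uniqueness.} Equation \eqref{ric} implies
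\begin{equation}\label{mod}
-\tfrac12\big(\log(1-|u|^2)\big)'=\Real(\bar qu)+\frac{2\eta|u|^2}{1-|u|^2}.
\end{equation}
Two solutions satisfy $(u_1-u_2)'=-(2i\lambda+\bar q(u_1+u_2))(u_1-u_2)$. Hence
\[
S=\frac{|u_1-u_2|^2}{(1-|u_1|^2)(1-|u_2|^2)}\quad\text{satisfies}\quad
S'=4\eta\Big(1+\sum_{j=1}^2\frac{|u_j|^2}{1-|u_j|^2}\Big)S\ge4\eta S.
\]
Since $S$ is bounded, it vanishes.

\emph{Estimates for $q\in X^1$.} By \eqref{beta},
\begin{equation}\label{yeq}
y'+2i\lambda y+\bar q(2\beta r+y)y=f,\qquad f=p-\beta r'-\beta^2r(m+\bar pr).
\end{equation}
Here $f\in L^2$, $\|f\|_{H^{s_0}}\le C$ and $\|y\|_\infty\le C$. Put
\[
w=(1-|u|^2)^{-1}\exp\big(-\tfrac12\Real(\beta r\bar r')\big).
\]
We have $\bar qr=|r|^2+\frac14|r'|^2-\frac14(r\bar r')'$. Together with $\Real\beta<0$ and \eqref{mod}, this gives
\[
\Real\big(2i\lambda+\bar q(u+\beta r)\big)\le-2\eta+\tfrac12(\log w)'.
\]
Therefore
\begin{equation}\label{ener}
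(w|y|^2)'\ge4\eta w|y|^2+2w\Real(f\bar y).
\end{equation}
Since $w$ is bounded above and below, \eqref{ener} shows that $y\in L^2$. Then $y\in H^1$ by \eqref{yeq}.

The product estimates give $\|\bar q(2\beta r+y)y\|_{H^{s_0}}\le C\|y\|_{H^\tau}$. Along a ray, the norm of $(\del_x+2i\lambda)^{-1}:H^{s_0}\to H^\tau$ is $O(|\lambda|^{\tau-s_0-1})$. So \eqref{yeq} yields $\|y\|_{H^\tau}\lesssim|\lambda|^{\tau-s_0-1}$ for large $\lambda$ on the ray. In particular $|u(x,i\kappa_0)|\le\frac12$ for some $\kappa_0=\kappa_0(M)$. The Schwarz--Pick lemma in $\lambda$ now gives the first bound in \eqref{poly}.

Next, \eqref{yeq} and interpolation of $H^\tau$ between $L^2$ and $H^{1+s_0}$ give
\[
\|y\|_{H^{1+s_0}}\le C(1+\Lambda\|y\|_2).
\]
We have $C^{-1}\le w\le C\Lambda$, and $w$ is a Lipschitz function of $(u,r,r')$ with constant $C\Lambda^2$. The description of $H^{1+s_0}$ by first differences therefore gives $\|wy\|_{H^{1+s_0}}\le C\Lambda^2(1+\|y\|_{H^{1+s_0}})$. Integrating \eqref{ener} over $\R$, we obtain
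\[
\|y\|_2^2\le C\eta^{-1}\|f\|_{H^{s_0}}\|wy\|_{H^{-s_0}}\le C\Lambda^3(1+\Lambda\|y\|_2).
\]
This proves the second bound in \eqref{poly}.

\emph{General $q$.} Let $q_j\rightharpoonup q$, where the $u_j$ exist and obey \eqref{poly}. A subsequence of $u_j$ converges in $H^\tau_{\mathrm{loc}}$, while $q_j\to q$ weakly in $H^{s_0}_{\mathrm{loc}}$. The limit thus solves \eqref{ric} and inherits the estimates. By uniqueness the whole sequence converges. Applied to mollifications, this proves existence. Applied again, it proves the last claim.
\end{proof}

For rough $q$ we define $v$ by \eqref{refl}. Lemma \ref{weyl} applies to it with $v+\beta\bar r$ in place of $y$. At $\lambda=i\kappa$, $\kappa>0$, we can solve \eqref{ric} and its conjugate for $q$:
\begin{equation}\label{inv}
q=-\frac{2\kappa u}{1-|u|^2}+\frac{u'+u^2\bar u'}{1-|u|^4}.
\end{equation}

The next lemma isolates the part of $\bar qu-\beta$ that need not be integrable. It consists of a mass term and a phase term, as in the renormalization of the transmission coefficient in \cite{KL1,KL2}.

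\begin{lemma}\label{dens}
Let $q\in X^1$ with $E^{s_0}(q)\le M$. For every bounded interval $I$,
\[
\int_I(\bar qu-\beta)\dd x=\frac1{2iz}\int_I(m+\beta r\bar r')\dd x+R_I(\lambda),\qquad|R_I|\le C(M)\Lambda^{11}.
\]
Along each ray $R_I\to0$, uniformly in $I$ and $q$.
\end{lemma}

\begin{proof}
Subtract $\bar r(u'-q+2i\lambda u+\bar qu^2)=0$ from $2iz(\bar qu-\beta)$. With \eqref{beta} and $u=\beta r+y$ we find
\begin{align*}
2iz(\bar qu-\beta)={}&m+\beta r\bar r'-(\bar ru)'+\bar r'y-(\beta m+\bar ry)^2\\
&+\bar rp+(1-\beta^2m)r\bar p+\bar py\,(2iz-2\beta|r|^2-\bar ry).
\end{align*}
The third, fourth and fifth terms contribute at most $C(1+\|y\|_2)^2$ to the integral. The next two contribute $O(1)$ after an integration by parts, since $p=-\frac14r''$. For the last term we use $|\int_I\bar p\varphi|\lesssim\|p\|_{H^{s_0}}\|\varphi\|_{H^\tau}$. Altogether
\[
|R_I|\le C|z|^{-1}(1+\|y\|_{H^\tau})^2+C\|y\|_{H^\tau},
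\]
and Lemma \ref{weyl} concludes the proof.
\end{proof}

\section{Transfer matrices and rigidity}\label{sec3}

\subsection{A relation between potentials}

For $q\in X^{s_0}$ let $\Psi=\Psi(x,\lambda;q)=\left(\begin{smallmatrix}1&u\\v&1\end{smallmatrix}\right)$. By Lemma \ref{weyl}, $\|\Psi^{-1}\|\le C\Lambda$, and $\Psi$ tends to the identity along rays.

\begin{definition}\label{def}
Let $P$ be a real polynomial and $q_0,q_1\in X^{s_0}$. We write $q_0\sim_Pq_1$ if for every $x\in\R$ there is an entire function $T:\C\to SL_2(\C)$ of finite order with the following properties. It satisfies $T(\bar\lambda)=\sigma_1\overline{T(\lambda)}\sigma_1$, and on $\C_+$ we have
\begin{equation}\label{rel}
T(\lambda)\Psi(x,\lambda;q_0)=\Psi(x,\lambda;q_1)\diag\big(\mu_-(\lambda),\mu_+(\lambda)\big),
\end{equation}
where $\mu_+e^{-izP}\to1$ along every ray.
\end{definition}

Taking determinants in \eqref{rel} gives
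\begin{equation}\label{det}
\mu_-\mu_+=\frac{1-u_0v_0}{1-u_1v_1}.
\end{equation}

\begin{lemma}[Rigidity]\label{rigid}
If $q_0\sim_Pq_1$ and $q_1\sim_Qq_2$, then $q_1\sim_{-P}q_0$ and $q_0\sim_{P+Q}q_2$. Given $q_0$ and $P$, there is at most one $q_1$ with $q_0\sim_Pq_1$.
\end{lemma}

\begin{proof}
For the first claim, invert and multiply the matrices $T$. For the second it then suffices to show that $q_0\sim_0q_1$ implies $q_0=q_1$.

In this case \eqref{rel} and \eqref{det} show that $T$ tends to the identity along every ray. By symmetry the same holds in the lower half-plane. Finitely many nonreal half-lines divide $\C$ into sectors that are as narrow as we like. Since $T$ has finite order, it is bounded by the Phragm\'en--Lindel\"of principle. So it is the identity, by Liouville's theorem. Thus $u_0=u_1$ at every $x$, and \eqref{inv} gives $q_0=q_1$.
\end{proof}

\subsection{Uniform bounds for the transfer matrix}

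We need an elementary case of a theorem of Y.~Domar \cite{Domar}. The proof is the one used for mean value inequalities in \cite{FS}.

\begin{lemma}\label{domar}
Let $N\ge1$. Let $W\ge0$ be continuous and subharmonic near the disc $|\lambda-\lambda_0|\le1$, and assume $W\le K|\Imag\lambda|^{-N}$ on this disc. Then $W(\lambda_0)\le C_NK$.
\end{lemma}

\begin{proof}
Let $\vartheta=\frac1{2N}$, $d=1-|\lambda-\lambda_0|$ and $S=\max d^{2/\vartheta}W$. The mean value inequality on the disc of radius $d/2$ about $\lambda$ gives
\[
W(\lambda)\lesssim_Nd^{-2}(Sd^{-2/\vartheta})^{1-\vartheta}\int_{d>0}W^\vartheta.
\]
Hence $S\lesssim_NS^{1-\vartheta}\int_{d>0}W^\vartheta\lesssim_NS^{1-\vartheta}K^\vartheta$.
\end{proof}

\begin{proposition}\label{transfer}
Let $q\in C(I;X^n)$ solve \eqref{GPn}, and let $0,t\in I$. Then $q(0)\sim_{tP_n}q(t)$.

Assume that $|t|$, $E^{s_0}(q(0))$ and $E^{s_0}(q(t))$ are at most $M$. Then the matrix $T$ can be chosen such that
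\[
\log\|T(\lambda)\|\le C(n,M)(1+|\lambda|)^{C(n)}\qquad\text{on }\C.
\]
The rate of convergence of $\mu_+e^{-itzP_n}$ along a ray depends only on $n$, $M$ and the ray.
\end{proposition}

\begin{proof}
\emph{Step 1: Construction of $T$.} On compact time intervals, $B$ is bounded and continuous and belongs to $C_tH^1_{\mathrm{loc}}$. Define $T$ by $T_t=BT$, with $T$ the identity at $t=0$. Then $T$ is entire in $\lambda$, has determinant one, and has the required symmetry.

By \eqref{zc}, $Z=T_x-A(t)T+TA(0)$ solves $Z_t=BZ$ with $Z(0)=0$. So $Z=0$, and $T$ maps solutions of $\psi'=A(0)\psi$ to solutions of $\psi'=A(t)\psi$. Since $T$ is bounded in $x$, it preserves square integrability at either end. This proves \eqref{rel}.

\emph{Step 2: The multiplier.} Let $\psi(t,x)=T(t,x)\psi(0,x)$ be the solution parallel to $(u,1)^T$. Then $\mu_+=\psi_2(t,x)/\psi_2(0,x)$, so that
\[
\log\mu_+=\int_0^t(B_{21}u+B_{22})\dd t',\qquad\del_x\log\mu_+=\big[\bar qu\big]_0^t.
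\]
As $x\to\infty$ we have $|q|\to1$, $u-\beta q\to0$, and $q^{(j)}\to0$ for $1\le j\le n-1$. By \eqref{Pn}, $B_{21}u+B_{22}$ tends to $P_n(\beta+i\lambda)=izP_n$. Dominated convergence gives $\log\mu_+\to itzP_n$.

Now fix $x$. Apply Lemma \ref{dens} on $[x,Y]$ at the times $0$ and $t$. As $Y\to\infty$ we get
\[
\log\mu_+=itzP_n+\frac{a_1(Y)+a_2(Y)\beta}{2iz}+R_Y(\lambda)+o(1),
\]
where $a_1(Y),a_2(Y)\in\C$ do not depend on $\lambda$. Evaluation at two values of $\lambda$ shows that they stay bounded. Passing to a subsequence, we obtain $a=(a_1,a_2)\in\C^2$ with
\begin{equation}\label{mu}
\log\mu_+=itzP_n+\frac{a_1+a_2\beta}{2iz}+R(\lambda),\qquad|R|\le C\Lambda^{11}.
\end{equation}
Here $R\to0$ along each ray, at a rate depending only on $M$ and the ray.

\emph{Step 3: A bound for $a$.} The function $W=\log\|T\|\ge0$ is subharmonic on $\C$, and $W(\bar\lambda)=W(\lambda)$. By \eqref{rel}, \eqref{det} and \eqref{poly}, it differs from $|\log|\mu_+||$ by at most $C\Lambda$ on $\C_+$. So there is $N=N(n)$ such that
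\begin{equation}\label{W}
|W-H_a|\le C\Lambda^N\quad\text{on }\C_+,\qquad H_a=\Big|\Real\frac{a_1+a_2\beta}{2iz}\Big|\le\frac{|a|}{\eta}.
\end{equation}
Lemma \ref{domar} yields $W\le C_1|a|+C$ for $|\lambda|\le2$, where $C_1$ depends only on $N$.

On the other hand, $H_a$ is unbounded on $\mc D=\C_+\cap\{|\lambda|<2\}$ whenever $a\ne0$. Indeed, $a_1+a_2\beta\to a_1\mp ia_2$ as $\lambda\to\pm1$, and one of these limits is nonzero. At the same time $z\to0$, with an argument that ranges over an interval of length $\pi/2$.

By compactness of the unit sphere of $\C^2$, there is therefore a finite set $\mc K\subset\mc D$, depending only on $C_1$, with $\max_{\mc K}H_a\ge2C_1|a|$ for all $a$. On $\mc K$, \eqref{W} gives $2C_1|a|\le C_1|a|+C$. Hence $|a|\le C(n,M)$.

Now \eqref{W} and Lemma \ref{domar} give the polynomial bound for $W$ on $\C$, and \eqref{mu} gives the uniform convergence along rays.
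\end{proof}

\begin{proposition}\label{closed}
Let $q_j(\cdot)$ be regular solutions of \eqref{GPn}. Suppose that $t_j\to t$, $q_j(0)\rightharpoonup q_0$ and $q_j(t_j)\rightharpoonup q_1$. Then $q_0\sim_{tP_n}q_1$.
\end{proposition}

\begin{proof}
Fix $x$. By Proposition \ref{transfer} and Montel's theorem, a subsequence of the matrices $T_j$ converges locally uniformly to an entire function of finite order. The Weyl functions converge by Lemma \ref{weyl}, so \eqref{rel} passes to the limit. So does the behavior along rays, because it is uniform in $j$.
\end{proof}

\section{Conserved energies}\label{sec4}

\subsection{A nonnegative density}

In this section $\lambda=i\kappa$ with $\kappa\ge1$, and $k=\sqrt{\kappa^2+1}$. Then $\beta=\kappa-k$ is real. We define
\[
h=\frac12\Big(\frac{1+|u|^2}{1-|u|^2}+\frac{1+|v|^2}{1-|v|^2}\Big),\qquad\gamma=\Real\frac{1+uv}{1-uv},
\]
and
\[
e_\kappa=\frac{\kappa^2}{k}h+k\gamma-2\kappa,\qquad\mc E_\kappa(q)=\int_\R e_\kappa\dd x.
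\]
From $h=\frac{1-|uv|^2}{(1-|u|^2)(1-|v|^2)}$ and $\gamma=\frac{1-|uv|^2}{|1-uv|^2}$ one computes
\[
e_\kappa=\frac{(\kappa h-k)^2}{kh}+k\,\frac{|1-uv|^2|u+\bar v|^2-4(\Imag uv)^2}{|1-uv|^2(1-|uv|^2)}.
\]
Note that $|\Imag uv|\le|v||u+\bar v|$ and $\frac k\kappa=\frac{1+\beta^2}{1-\beta^2}$. Hence, with absolute constants,
\begin{equation}\label{coer}
e_\kappa\approx\kappa\big(|u+\bar v|^2+(|u|^2-\beta^2)^2\big)\qquad\text{if }|u|,|v|\le\tfrac14.
\end{equation}
We only use $\mc E_\kappa$ under this condition. By Lemma \ref{weyl}, the condition holds and $\mc E_\kappa$ is finite when $E^{s_0}(q)\le M$ and $\kappa\ge\kappa_1(M)$.

\begin{lemma}\label{cons}
For a regular solution, $\int_{-Y}^Y[h]_0^t\dd x$ and $\int_{-Y}^Y[\gamma]_0^t\dd x$ tend to zero as $Y\to\infty$. In particular, $\mc E_\kappa$ is conserved.
\end{lemma}

\begin{proof}
Let $\psi$ be as in the proof of Proposition \ref{transfer}, and put $g=\log(|\psi_2|^2-|\psi_1|^2)$. Then $g_x=-2\kappa\frac{1+|u|^2}{1-|u|^2}$. The derivative $g_t$ is a function of $B$ and $u$, so it has the same limit at $x=\pm\infty$. The same argument applies to $v$, which proves the claim for $h$.

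The matrix $\Pi=\Psi\sigma_3\Psi^{-1}$ satisfies $\Pi_x=[A,\Pi]$ and $\Pi_t=[B,\Pi]$. Differentiating \eqref{zc} in $\lambda$, we obtain
\[
\del_t\tr(\Pi\,\del_\lambda A)=\del_x\tr(\Pi\,\del_\lambda B),\qquad\tr(\Pi\,\del_\lambda A)=-2i\frac{1+uv}{1-uv}.
\]
Again the flux has the same limit at both ends.
\end{proof}

We compare $\mc E_\kappa$ with norms of the rescaled potential. Let $b=1/\kappa$, $\tilde q(x)=bq(bx)$ and $\tilde r=J\tilde q$, and set
\[
\omega_\kappa=\|\tilde r'\|_2+\||\tilde r|^2-b^2\|_2,\qquad\nu_\kappa=\|\tilde r'\|_{H^{1+s_0}}.
\]

\begin{lemma}\label{comp}
There are $\eps_0,C>0$, depending only on $s_0$, with the following property. If $\eps=b+\omega_\kappa+\nu_\kappa\le\eps_0$, then $|u|,|v|\le\frac14$ and
\[
C^{-1}\omega_\kappa-C\eps^{1/2}\nu_\kappa\le\mc E_\kappa^{1/2}\le C\omega_\kappa+C\eps^{1/2}\nu_\kappa.
\]
\end{lemma}

\begin{proof}
We rescale and drop the tildes. Then \eqref{ric} reads $u'-2u=q-\bar qu^2$, and $\|r\|_\infty\lesssim\eps^{1/2}$. The function $U=-r/(1+\sqrt{1+|r|^2})$ solves $r+2U-\bar rU^2=0$. For $u=U-\frac14r'+\phi$ the equation becomes
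\[
(\del_x-2)\phi=-(U+\tfrac12r)'-\bar pu^2-\bar r(u^2-U^2).
\]
On the ball $\|\phi\|_{H^{1+s_0}}\le\nu_\kappa$ we have $\|u\|_{\mc M}\lesssim\eps^{1/2}$. Also $|(U+\frac12r)'|\lesssim|r|^2|r'|$ and $\|p\|_{H^{s_0}}\lesssim\nu_\kappa$. So on this ball the right-hand side is $O(\eps\nu_\kappa)$ in $H^{s_0}$, with Lipschitz constant $O(\eps)$. The contraction principle gives a solution with $\|\phi\|_{H^{1+s_0}}\lesssim\eps\nu_\kappa$. By the uniqueness in Lemma \ref{weyl}, it yields the Weyl function.

By \eqref{refl}, we similarly have $\bar v=-U-\frac14r'+O(\eps\nu_\kappa)$ in $H^{1+s_0}$. Thus, in $L^2$,
\[
u+\bar v=-\tfrac12r'+O(\eps\nu_\kappa),\qquad|u|^2-\beta^2=|U|^2-\beta^2+O(\eps^{1/2}\nu_\kappa).
\]
Finally, $|U|^2$ is a bi-Lipschitz function of $|r|^2$ near zero, and it equals $\beta^2$ when $|r|=b$. The claim follows from \eqref{coer}, where the rescaling absorbs the factor $\kappa$.
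\end{proof}

\subsection{A priori bounds and equicontinuity}

For $s\ge1$ we use a second family of conserved quantities. Let $R=(k^2-\del_x^2)^{-1}$. For a Hermitian matrix potential $V\in L^1\cap H^\infty$ and large $k$, define
\[
\alpha(k;V)=\sum_{\ell\ge1}\frac{(-1)^\ell}{\ell}\tr(RV)^\ell.
\]
The Lax operator $L$ is given by $L-\lambda=i\sigma_3(\del_x-A)$. It satisfies
\[
L^2+\kappa^2=k^2-\del_x^2+V,\qquad V=\begin{pmatrix}|q|^2-1&q'\\ \bar q'&|q|^2-1\end{pmatrix}.
\]
On the diagonal, the kernel of $(L-\lambda)^{-1}$ has the one-sided limits $\frac i2(\Pi\mp1)\sigma_3$. Both have trace $i\frac{1+uv}{1-uv}$. Along a regular solution we therefore have
\[
\del_k\alpha=-2k\tr\big[(L^2+\kappa^2)^{-1}-R\big]=-2k\int_\R\Big(\frac\gamma\kappa-\frac1k\Big)\dd x.
\]
Since $\alpha\to0$ as $k\to\infty$, Lemma \ref{cons} shows that $\alpha(k;V(t))=\alpha(k;V(0))$ for large $k$.

\begin{lemma}\label{high}
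Let $\rho\ge0$. Let $V_0,V_1\in L^1\cap H^\infty$ be Hermitian, with $\alpha(k;V_0)=\alpha(k;V_1)$ for all large $k$. Then $\|V_1\|_{H^\rho}$ is bounded in terms of $\rho$ and $\|V_0\|_{H^\rho}$. If $V_0$ ranges over a bounded equicontinuous subset of $H^\rho$, then so does $V_1$.
\end{lemma}

The proof is in Appendix \ref{app}.

\begin{proposition}\label{apriori}
Let $s>-\frac12$. Consider a family of regular solutions with $E^s(q(0))\le M$. Then $E^s(q(t))\le C(s,M)$ for all $t$. If the functions $q'(0)$ are equicontinuous in $H^{s-1}$, then so is the set of all $q'(t)$, $t\in\R$.
\end{proposition}

\begin{proof}
\emph{The case $s<1$.} Let $K$ and $\kappa$ range over powers of two, and put $r_\kappa=(1-\frac1{4\kappa^2}\del_x^2)^{-1}q$. Then $\omega_\kappa=\kappa^{-3/2}(\|r_\kappa'\|_2+\||r_\kappa|^2-1\|_2)$. We define
\[
\Omega_K^2=\sum_{\kappa\ge K}\kappa^{2s+1}\omega_\kappa^2,\qquad\|q'\|_{(K)}^2=\int(K+|\xi|)^{2s-2}|\widehat{q'}|^2\dd\xi.
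\]
Since $s_0<s<1$, Plancherel's theorem and summation of geometric series give
\begin{equation}\label{sum}
\sum_{\kappa\ge K}\kappa^{2s+1}\nu_\kappa^2\approx\sum_{\kappa\ge K}\kappa^{2s-2}\|r_\kappa'\|_2^2\approx\|q'\|_{(K)}^2\lesssim\Omega_K^2.
\end{equation}
The symbol of $q\mapsto r_\kappa-r$ is $O(\min(1,\xi^2)(1+|\xi|/\kappa)^{-2})$. Hence
\begin{equation}\label{diff}
\begin{aligned}
\|r_\kappa-r\|_2&\lesssim\kappa^{\max(0,-s)}\|q'\|_{H^{s-1}},\\
\|r_\kappa-r\|_\infty&\lesssim\kappa^{\max(0,\frac12-s)}\log(2\kappa)\|q'\|_{H^{s-1}}.
\end{aligned}
\end{equation}
Because $-\frac12<s<1$, it follows that $\kappa^{s-1}\||r_\kappa|^2-1\|_2\le C(M)\kappa^{-\delta}$ for some $\delta=\delta(s)>0$, whenever $E^s(q)\le M$. Thus
\begin{equation}\label{up}
\Omega_K\le C\|q'\|_{(K)}+C(M)K^{-\delta}.
\end{equation}
Conversely, \eqref{sum} and \eqref{diff} with $\kappa=K$ bound $E^s(q)$ in terms of $K$ and $\Omega_K$.

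By \eqref{sum}, $\omega_\kappa+\nu_\kappa\lesssim K^{-s-1/2}\Omega_K$ for $\kappa\ge K$. So there is $\eps_1(s)>0$ for which Lemma \ref{comp} and \eqref{sum} give
\[
\sum_{\kappa\ge K}\kappa^{2s+1}\mc E_\kappa\approx\Omega_K^2\qquad\text{if }K^{-1}+K^{-s-1/2}\Omega_K\le\eps_1.
\]
The sum on the left is conserved, and $\Omega_K(q(t))$ is continuous in $t$. By \eqref{up}, $\Omega_K(q(0))\le C(M)$ for all $K$. A continuity argument now shows that, for $K\ge K_0(M)$ and all $t$,
\[
\|q'(t)\|_{(K)}\lesssim\Omega_K(q(t))\lesssim\Omega_K(q(0))\lesssim\|q'(0)\|_{(K)}+C(M)K^{-\delta}.
\]
The choice $K=K_0$ gives the bound on $E^s$. A bounded subset of $H^{s-1}$ is equicontinuous exactly when $\|\cdot\|_{(K)}\to0$ uniformly on it as $K\to\infty$. This gives the second claim.

\emph{The case $s\ge1$.} Initially $|q|^2-1=m+2\Real(\bar rp)+|p|^2$ is bounded in $H^s$, and hence equicontinuous in $H^{s-1}$. Lemma \ref{high} with $\rho=s-1$ gives both claims for $q'$. The case $s=0$ bounds $\|m\|_2$.
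\end{proof}

\subsection{Tightness}

Let $\chi$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$, and put $\chi_Y=\chi(\cdot/Y)$. We call a bounded sequence $(f_j)$ in $H^\rho$ or $L^1$ \emph{tight} if $\sup_j\|\chi_Yf_j\|\to0$ as $Y\to\infty$.

Tightness is preserved by multiplication with bounded sequences of multipliers. It is also preserved by $\del_x$ and $J$, whose commutators with $\chi_Y$ are $O(1/Y)$. By interpolation, a sequence that is tight in $L^2$ and bounded in $H^{1+s_0}$ is tight in $H^\tau$.

\begin{lemma}\label{tight}
Let $E^{s_0}(q_j)\le M$ and $\kappa\ge\kappa_2(M)$. Then $e_\kappa(q_j)$ is tight in $L^1$ if and only if $r_j'$ and $m_j$ are tight in $L^2$.
\end{lemma}

\begin{proof}
We suppress the index $j$. Assume that $r'$ and $m$ are tight. Then $r'$ is tight in $H^\tau$, so the function $f$ in \eqref{yeq} is tight in $H^{\tau-1}$. We have
\[
\chi_Yy=(\del_x-2\kappa)^{-1}\big[\chi_Yf+\chi_Y'y-\bar q(2\beta r+y)\chi_Yy\big].
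\]
For large $\kappa$, the last term contributes at most $\frac12\|\chi_Yy\|_{H^\tau}$ to the $H^\tau$ norm. Hence $y$ is tight in $H^\tau$, and so is $v+\beta\bar r$. Since
\[
u+\bar v=y+\overline{v+\beta\bar r},\qquad|u|^2-\beta^2=\beta^2m+2\beta\Real(\bar ry)+|y|^2,
\]
\eqref{coer} shows that $e_\kappa$ is tight.

Conversely, let $e_\kappa$ be tight. Then $|u|^2-\beta^2$ is tight in $L^2$, and $u+\bar v$ is tight in $H^\tau$. The Riccati equations give
\[
(u-\bar v)'=\big(2\kappa-\bar q(u-\bar v)\big)(u+\bar v),
\]
so $u'$ is tight in $H^{\tau-1}$. Write \eqref{inv} as $q=\varrho+\pi$, with $\varrho=-2\kappa u/(1-|u|^2)$. Then $\varrho'$ and $\pi$ are tight in $H^{\tau-1}$. Moreover $|\varrho|^2-1$ is tight in $L^2$, since $|\varrho|=1$ when $|u|=|\beta|$. Therefore
\[
r'=J\varrho'+J\pi',\qquad r-\varrho=\tfrac14J\varrho''+J\pi
\]
are tight in $L^2$. So is $m=|\varrho|^2-1+O(|r-\varrho|)$.
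\end{proof}

\section{Well-posedness results}\label{sec5}

\subsection{Global well-posedness of the \GP{} hierarchy}

\begin{proof}[Proof of Theorem \ref{main}]
Let $q\in X^s$ and $t\in\R$. Take any regular solutions $q_j(\cdot)$ with $q_j(0)\to q$ in $X^s$, and any $t_j\to t$.

\emph{Step 1: Weak convergence.} By Proposition \ref{apriori}, $E^s(q_j(t_j))$ is bounded. By Proposition \ref{closed}, every weak limit point $\tilde q\in X^s$ satisfies $q\sim_{tP_n}\tilde q$. By Lemma \ref{rigid}, this relation determines $\tilde q$. We define $\Phi_n(t)q=\tilde q$ and obtain
\[
q_j(t_j)\rightharpoonup\Phi_n(t)q.
\]
The bound in (i) follows by lower semicontinuity. Lemma \ref{rigid} gives the group law and the commutation of the flows. Proposition \ref{transfer} and Lemma \ref{rigid} give (iii). In particular, $\Phi_n$ extends the solution map on $1+C_c^\infty$.

\emph{Step 2: Conservation of $\mc E_\kappa$.} Let $\kappa$ be large. By Lemma \ref{weyl}, $e_\kappa(q_j(0))\to e_\kappa(q)$ locally uniformly. By Lemma \ref{tight} this sequence is tight, so $\mc E_\kappa(q_j(0))\to\mc E_\kappa(q)$. Similarly $e_\kappa(q_j(t_j))\to e_\kappa(\tilde q)$ pointwise. Since $e_\kappa\ge0$, Fatou's lemma and Lemma \ref{cons} give
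\[
\mc E_\kappa(\tilde q)\le\lim_j\mc E_\kappa(q_j(t_j))=\mc E_\kappa(q).
\]
As $q=\Phi_n(-t)\tilde q$, the reverse inequality also holds for large $\kappa$. Thus $\mc E_\kappa(\tilde q)=\mc E_\kappa(q)$.

\emph{Step 3: Strong convergence.} The nonnegative functions $e_\kappa(q_j(t_j))$ converge pointwise, and their integrals converge to the integral of the limit. They therefore converge in $L^1$, and so they are tight. By Lemma \ref{tight}, $r_j'(t_j)$ and $m_j(t_j)$ are tight in $L^2$. They converge locally in $L^2$, and hence in $L^2$.

The convergent sequence $q_j'(0)$ is equicontinuous in $H^{s-1}$. By Proposition \ref{apriori}, so is $q_j'(t_j)$. Hence $q_j(t_j)\to\Phi_n(t)q$ in $X^s$.

Now let $(t_j,q^j)\to(t,q)$ in $\R\times X^s$, with arbitrary $q^j$. By what we have just proved, there are regular solutions with
\[
d^s(q_j(0),q^j)+d^s\big(q_j(t_j),\Phi_n(t_j)q^j\big)\le1/j.
\]
It follows that $\Phi_n(t_j)q^j\to\Phi_n(t)q$. So the extension is continuous, and it is unique by density.

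\emph{Step 4: Proof of (ii).} Let $l=\lfloor n/2\rfloor$. We claim that $G_n:X^l\to H^{-n}$ is continuous.

By (K1), the part of $G_n$ without derivatives is divisible by $|q|^2-1$, and the nonlinear monomials contain at most $n-2\le2l-1$ derivatives. By the Leibniz rule, each monomial with a derivative is a sum of derivatives, of order between $0$ and $n$, of products of the following kind. One factor has between $1$ and $l$ derivatives, and all others have at most $l-1$. Along a convergent sequence in $X^l$, the first factor converges in $L^2$, as does $|q|^2-1$. The other factors converge boundedly and locally uniformly. This proves the claim.

For $s\ge l$ we can therefore pass to the limit in the integrated equation:
\[
\Phi_n(t)q-q=-i\int_0^tG_n(\Phi_n(t')q)\dd t'.
\]
The left-hand side is thus continuous in $(t,q)$ with values in $H^{-n}$. Its $x$-derivative is continuous with values in $H^{s-1}$. Hence it is continuous with values in $H^s$, which proves (ii).
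\end{proof}

\subsection{Ill-posedness for $s\le-\frac12$}

\begin{proof}[Proof of Theorem \ref{ill}]
Let $\mc I(\varphi)=\int F_n(\varphi)\dd x$ for $\varphi\in C_c^\infty$. By (K1), its part of highest degree is a nonzero multiple of $\int|\varphi|^n\varphi$ or of $\int|\varphi|^{n-1}\varphi'$. Neither functional vanishes identically; for the second, let $\varphi$ traverse a suitable loop and use Green's theorem. Test functions of mean zero are dense in $H^1$, so this part is nonzero at some $\varphi$ with $\int\varphi=0$. Then $\mc I(\eps\varphi)$ is a nonzero polynomial in $\eps$. We may thus assume that
\[
\int\varphi=0,\qquad\mc I(\varphi)\ne0,\qquad\|\varphi\|_{\dot H^{-1/2}}\text{ is as small as we wish.}
\]

For $0<b\le1$ let $q_b$ be the regular solution with data $1+b^{-1}\varphi(x/b)$. Put $\tilde q(t,x)=bq_b(b^nt,bx)$ and $\tilde p=\tilde q-b$. If $G_n=\sum_jc_jF_j$, then $c_n=1$ and
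\[
i\tilde q_t=G^b(\tilde q),\qquad G^b=\sum_jc_jb^{n-j}F_j,\qquad\tilde p(0)=\varphi.
\]
The matrix $\tilde V(x)=b^2V(bx)$ has the entries $|\tilde q|^2-b^2$, $\tilde q'$ and $\overline{\tilde q}{}'$, and $\alpha(k;\tilde V)=\alpha(k/b;V)$. By Lemma \ref{high}, $\tilde V$ is bounded in every $H^l$, uniformly in $t$ and $b$. The part of $G^b$ without derivatives is divisible by $|\tilde q|^2-b^2$. So $G^b(\tilde q)$ is also bounded in every $H^l$, and $\|\tilde p(t)-\varphi\|_{H^l}\le C_l|t|$.

Write $G^b(b+\tilde p)=\mc L_b\tilde p+\mc N_b(\tilde p)$, where $\mc N_b$ collects the terms of degree at least two. For $|t|\le1$,
\[
\|\mc N_b(\tilde p(t))-\mc N_0(\varphi)\|_1\le C(|t|+b),\qquad\int\mc N_0(\varphi)=\mc I(\varphi).
\]
Let $\zeta\in C_c^\infty((-1,1))$ with $|\zeta|\le\zeta(0)=1$. By homogeneity, $\mc L_b\tilde p$ is a combination of the terms $b^{n-j}\del_x^j\tilde p$ and their conjugates. After integration by parts, its pairing with $\zeta(bx)$ is $O_\zeta(b^{n-1/2})$. As $b\to0$ we obtain
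\[
\int(q_b(b^nt,x)-1)\zeta(x)\dd x=\int\tilde p(t,x)\zeta(bx)\dd x=-it\,\mc I(\varphi)+O(t^2)+o(1),
\]
where $O(t^2)$ is uniform in $\zeta$. Hence there are $t_0,c>0$, independent of $\zeta$, such that
\begin{equation}\label{mean}
\liminf_{b\to0}\Big|\int(q_b(b^nt_0,x)-1)\zeta(x)\dd x\Big|\ge c.
\end{equation}

If $s<-\frac12$, then $\|q_b(0)-1\|_{H^s}^2=\int\langle\xi\rangle^{2s}|\hat\varphi(b\xi)|^2\dd\xi\to0$, because $\hat\varphi(0)=0$. So \eqref{mean} proves the theorem in this case.

If $s=-\frac12$, then $\|q_b(0)-1\|_{H^{-1/2}}\le\|\varphi\|_{\dot H^{-1/2}}$. There are admissible $\zeta$ with arbitrarily small $H^{1/2}$ norm. By \eqref{mean}, the $H^{-1/2}(-1,1)$ norm of $q_b(b^nt_0)-1$ therefore tends to infinity. We conclude by taking a sequence of profiles $\varphi$ with $\|\varphi\|_{\dot H^{-1/2}}\to0$, and a sufficiently small $b$ for each.
\end{proof}

\appendix

\section{Proof of Lemma \ref{high}}\label{app}

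The argument follows the determinant method of \cite{KVZ}. Let $\alpha_\ell=\tr(RV)^\ell$. With the unitary Fourier transform and the Hilbert--Schmidt norm on matrices,
\begin{equation}\label{al}
\alpha_1=\frac1{2k}\int\tr V,\qquad\alpha_2=\frac1k\int\frac{|\hat V|^2}{\xi^2+4k^2}\dd\xi,\qquad|\alpha_\ell|\le\alpha_2^{\ell/2}\le\Big(\frac{\|V\|_2}{2k^{3/2}}\Big)^\ell
\end{equation}
for $\ell\ge2$. Comparing the terms of order $k^{-3}$ as $k\to\infty$, we find $\|V_0\|_2=\|V_1\|_2$. By analyticity, $\alpha(k;V_0)=\alpha(k;V_1)$ holds for all $k\ge K_0=1+\|V_0\|_2^{2/3}$.

Fix integers $\ell_0\ge2\rho+3$ and $D>\ell_0+\rho$. Define $c_j$ by the partial fraction expansion
\[
\frac{\theta^{D-1}}{\prod_{j=1}^{D+1}(\theta+4j)}=\sum_{j=1}^{D+1}\frac{c_j}{\theta+4j}.
\]
Expansion at $\theta=\infty$ and at $\theta=0$ shows that $\sum_jc_jj^{-a}=0$ for $a=0,\dots,D-1$. Let
\[
\Delta_\ell(k)=\sum_jc_j\sqrt j\,k\,\alpha_\ell(\sqrt j\,k).
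\]
Then $\sum_\ell\frac{(-1)^\ell}\ell\Delta_\ell(k)$ takes the same value at $V_0$ and $V_1$. We have $\Delta_1=0$ and
\[
\Delta_2(k)=\int\frac{k^2\xi^{2D-2}}{\prod_j(\xi^2+4jk^2)}|\hat V|^2\dd\xi.
\]
Summing over dyadic $k\ge K$, we get
\begin{equation}\label{quad}
\sum_{k\ge K}k^{2\rho+2}\Delta_2(k)\approx Q_K(V):=\int|\xi|^{2\rho}\min\Big(1,\frac{|\xi|}K\Big)^{2D-2-2\rho}|\hat V|^2\dd\xi.
\end{equation}

We claim that, for some $\delta>0$ and all $k\ge K_0$,
\begin{equation}\label{err}
\sum_{\ell\ge3}|\Delta_\ell(k)|\le Ck^{-2\rho-2-\delta}.
\end{equation}
Here $C$ depends on $\|V\|_2$ if $\rho<\frac34$, and on $\|V\|_{H^{\rho-1/8}}$ if $\rho\ge\frac34$.

If $\rho<\frac34$, then \eqref{al} bounds the sum by $Ck^{-7/2}$, which suffices. Let $\rho\ge\frac34$. The terms with $\ell>\ell_0$ are again covered by \eqref{al}. For $3\le\ell\le\ell_0$ we write
\[
k\alpha_\ell(k)=k^{2-2\ell}\int_{\xi_1+\dots+\xi_\ell=0}S_\ell(\xi/k)\tr\big(\hat V(\xi_\ell)\cdots\hat V(\xi_1)\big).
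\]
Up to a constant factor,
\[
S_\ell(\xi)=\int_\R\prod_{j=1}^\ell\big(1+(\theta+\xi_1+\dots+\xi_j)^2\big)^{-1}\dd\theta.
\]
This function is even, and it is bounded together with all its derivatives. The coefficients $c_j$ annihilate its Taylor terms of degree at most $2(D-\ell)$. Hence the symbol of $\Delta_\ell$ is bounded by a multiple of
\[
k^{2-2\ell}\min(1,|\xi|/k)^{2(D-\ell+1)}\le k^{-4}(|\xi|/k)^{2\rho-1}.
\]
The two largest of the $|\xi_j|$ are comparable, so
\[
|\Delta_\ell(k)|\lesssim k^{-2\rho-3}\|V\|_{H^{\rho-1/2}}^2\|\hat V\|_1^{\ell-2}.
\]
Since $\|\hat V\|_1\lesssim\|V\|_{H^{5/8}}$, this proves \eqref{err}.

We now argue by induction on $\rho$, in steps of $\frac18$. The constant in \eqref{err} is then controlled by $\|V_0\|_{H^\rho}$, for both $V_0$ and $V_1$. From \eqref{quad} and \eqref{err} we obtain
\[
Q_K(V_1)\le C\,Q_K(V_0)+C(\|V_0\|_{H^\rho})K^{-\delta}\qquad\text{for dyadic }K\ge K_0.
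\]
For fixed $K$, this and $\|V_1\|_2=\|V_0\|_2$ bound $\|V_1\|_{H^\rho}$. Letting $K\to\infty$ gives the statement on equicontinuity. \qed

\end{document}
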